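\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\def\EE{\mathbb E}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cF{\mathcal F}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\def\si{\sigma}
\def\De{\Delta}
\def\Ga{\Gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An exact Yamada--Watanabe criterion for the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which moduli of continuity of the noise coefficient guarantee a unique strong solution to the stochastic heat equation. The answer is an integral test, valid in every dimension for a class of noises that includes bounded covariances, Riesz kernels and one-dimensional space--time white noise. When the test fails, there are infinitely many solutions starting from zero, with distinct laws. For white noise the test is $\int_{0+}r^2\rho(r)^{-4}dr=\infty$. For the kernel $|x|^{-\alpha}$, H\"older continuity of order $\gamma$ suffices if and only if $\gamma\ge\frac12+\frac\alpha4$.
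\end{abstract}

\section{Introduction}

We work on a filtered probability space $(\Omega,\cF,P,\cF_t)$ with the usual conditions. Fix $d\ge1$, a $\si$-finite measure space $(U,\lambda)$ with separable $L^2(U,\lambda)$, and a nonzero, nonnegative, positive definite tempered measure $\Ga$ on $\RR^d$. Put
\[
\|f\|_\Ga^2=\iint f(x)f(x-z)\,\Ga(dz)\,dx .
\]
Let $W$ be a Gaussian noise on $\RR_+\times U\times\RR^d$, white in the first two variables and with covariance $\Ga$ in the third (see \cite{Dal}). Thus $\int\phi\,dW$ is an $\cF_t$-local martingale with bracket $\int_0^t\int_U\|\phi_s(a,\cdot)\|_\Ga^2\lambda(da)\,ds$. We study the stochastic partial differential equation (SPDE)
\begin{equation}\label{spde}
\partial_tu_t(x)=\tfrac12\De u_t(x)+H(t,x,u_t(x))+\int_UG(t,a,x,u_t(x))\,\dot W(t,da,x),\qquad u_0=F.
\end{equation}

Let $p_t$ be the kernel of the Brownian semigroup $T_t$. The roughness of the noise is measured by
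\[
q(t)=\int p_t\,d\Ga,\qquad \kappa(t)=\int_0^tq(s)\,ds .
\]
Throughout the paper we assume that, for some $K_0\ge1$ and $0\le\vt<1$,
\begin{equation}\label{noise}
q(s)\le K_0(t/s)^{\vt}q(t),\qquad 0<s\le t\le1 .
\end{equation}
This holds for every bounded covariance function, for $|x|^{-\alpha}$ with $\alpha<2\wedge d$, and for $\Ga=\delta_0$ when $d=1$.

A \emph{modulus} is a continuous nondecreasing function $\rho$ on $[0,1]$ such that $\rho(0)=0<\rho(1)$ and $\rho(r)/r$ is nonincreasing. Write $|\cdot|$ also for the norm of $L^2(U,\lambda)$. The coefficients are measurable and satisfy, for some constant $K>0$,
\begin{gather}
|G(t,\cdot,x,u_1)-G(t,\cdot,x,u_2)|\le K\rho(|u_1-u_2|)\qquad\text{if }|u_1-u_2|\le1,\label{mod}\\
|H(t,x,u_1)-H(t,x,u_2)|\le K|u_1-u_2|,\qquad |G(t,\cdot,x,u)|+|H(t,x,u)|\le K(1+|u|).\label{growth}
\end{gather}

Let $J(x)=\exp(-\sqrt{1+|x|^2})$ and $\cX_0=L^2(\RR^d,J\,dx)$, with inner product $\ip\cdot\cdot_0$ and norm $\|\cdot\|_0$. Let $\cX_1$ consist of the $f\in\cX_0$ with $|\nabla f|\in\cX_0$. The unweighted pairing is $\ip fg=\int fg\,dx$.

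\begin{definition}
Let $F\in\cX_0$. A \emph{weak solution} of \eqref{spde} is a continuous adapted $\cX_0$-valued process $u$, on some space carrying a noise $W$, such that for all $t\ge0$ and $f\in C_0^\infty(\RR^d)$, almost surely,
\begin{align*}
\ip{u_t}f={}&\ip Ff+\int_0^t\big(\tfrac12\ip{u_s}{\De f}+\ip{H(s,\cdot,u_s)}f\big)ds\\
&+\int_0^t\!\int_U\!\int_{\RR^d} G(s,a,x,u_s(x))f(x)\,W(ds\,da\,dx).
\end{align*}
The equation has a \emph{strong solution} if every noise $W$ drives a solution adapted to the completed filtration of $W$.
\end{definition}

For a modulus $\rho$ and $r>0$, set
\[
\tau_\rho(r)=\sup\{t\in[0,1]:\ \kappa(t)\rho(r)^2\le r^2\}.
\]
Roughly, this is the time that a noise of amplitude $\rho(r)$ needs to move the solution by $r$. Here is our main result.

\begin{thm}\label{main}
Let $\rho$ be a modulus.

\textup{(a)} Suppose that
\begin{equation}\label{test}
\int_0^1\frac{\tau_\rho(r)}{r^2}\,dr=\infty .
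\end{equation}
Then, under \eqref{mod} and \eqref{growth}, SPDE \eqref{spde} has a strong solution for every $F\in\cX_0$, and $\EE\sup_{t\le T}\|u_t\|_0^p<\infty$ for all $p,T<\infty$. The solution is unique pathwise and in law. Solutions $u^1,u^2$ with the same noise and initial values $F^1,F^2$ satisfy
\begin{equation}\label{L1}
\EE\ip{(u^1_t-u^2_t)^+}J\le e^{Ct}\ip{(F^1-F^2)^+}J .
\end{equation}

\textup{(b)} Suppose that \eqref{test} fails. Take $U$ to be a single point, $H=0$ and $F=0$. Then there is a coefficient $G=G(u)$ satisfying \eqref{mod} and \eqref{growth} for which both pathwise uniqueness and uniqueness in law fail.
\end{thm}

The main theorem of Xiong \cite[Theorem 1.2]{X} is the case of (a) in which $d=1$, $H=0$, $\rho(r)=\sqrt r$ and $\Ga$ is Lebesgue measure. For this $\Ga$ we have $\kappa(t)=t$, and \eqref{test} becomes the condition $\int_{0+}\rho^{-2}=\infty$ of Yamada and Watanabe \cite{YW}.

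Part (b) comes from a more precise statement. Call $\si:\RR_+\to\RR_+$ \emph{regular}, with indices $0<\beta\le\gamma<1$, if $\si(0)=0<\si(1)$, $r^{-\beta}\si(r)$ is nondecreasing and $r^{-\gamma}\si(r)$ is nonincreasing. Such a function is increasing and subadditive, so $u\mapsto\si(|u|)$ has modulus $\si$. With $U$ a single point, consider
\begin{equation}\label{scalar}
\partial_tu=\tfrac12\De u+\si(|u|)\dot W,\qquad u_0=0 .
\end{equation}

\begin{thm}\label{nonu}
Let $\si$ be regular with $\int_0^1\tau_\si(r)r^{-2}dr<\infty$. For every bounded continuous $\chi\ge0$ on $\RR^d$, SPDE \eqref{scalar} has a jointly continuous weak solution such that, for all $x$,
\[
\EE|u_t(x)|\le\int_0^tT_s\chi(x)\,ds\quad(t\ge0),\qquad \lim_{t\downarrow0}t^{-1}\EE|u_t(x)|=\chi(x).
\]
\end{thm}

We describe the two proofs briefly. For uniqueness, we approximate the functional $v\mapsto\int v^+J$ by its Moreau envelope in a negative Sobolev norm. The gradient of the envelope solves a double obstacle problem. Both the It\^o correction and the dissipation then live on the set where the obstacles are inactive, and on that set they can be compared point by point.

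For nonuniqueness, we add short pulses of drift with alternating signs. The pulses cancel in the limit, so the task is to show that the masses they create do not. A correlation inequality bounds the fraction of a pulse that is cancelled by the probability that an independent Brownian path meets the support of the older pulses. This probability is small when the integral in \eqref{test} converges.

Xiong used his theorem to realize the distribution functions of super-Brownian motion and of the Fleming--Viot process as strong solutions; see \cite{HLY,WYZ} for later work in that direction. He pointed out that the theorem does not reach singular covariances. For scalar noise with bounded covariance, the Yamada--Watanabe condition had been shown to suffice by Mytnik, Perkins and Sturm \cite{MPS}. For the kernel $|x|^{-\alpha}$ they needed a H\"older exponent $\gamma>\frac12+\frac\alpha2$, which Rippl and Sturm \cite{RS} lowered to $\gamma>\frac12+\frac\alpha4$. For white noise, Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\gamma>\frac34$. Mueller, Mytnik and Perkins \cite{MMP} disproved it for $|u|^\gamma$ with $\gamma<\frac34$. Recently Li, Xiong and Yang \cite{LXY} proved uniqueness and weighted $L^1$ stability at $\gamma=\frac34$, by comparison with linear equations on short time intervals.

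Our first application locates all of these thresholds exactly.

\begin{thm}\label{riesz}
Let $\Ga(dx)=|x|^{-\alpha}dx$ with $0\le\alpha<2\wedge d$, or let $\Ga=\delta_0$ and $d=\alpha=1$. Then \eqref{test} is equivalent to
\[
\int_0^1r^{2\alpha/(2-\alpha)}\rho(r)^{-4/(2-\alpha)}\,dr=\infty .
\]
In particular, $\rho(r)=r^\gamma$ satisfies \eqref{test} if and only if $\gamma\ge\gamma_c:=\frac12+\frac\alpha4$. Let $\si(r)=r^\gamma\log^m(A+1/r)$, with $0<\gamma<1$, $m\in\RR$ and $A$ large. Then zero is the only solution of \eqref{scalar} if and only if either $\gamma>\gamma_c$, or $\gamma=\gamma_c$ and $m\le\frac{2-\alpha}4$.
\end{thm}

For Riesz kernels with $\alpha>0$, to our knowledge neither the endpoint $\gamma_c$ nor the optimality of the exponent in \cite{RS} was known. For white noise, the theorem moves the boundary past \cite{LXY} on one side and past \cite{MMP} on the other. The modulus $r^{3/4}\log^{1/4}(1/r)$ gives uniqueness, and $r^{3/4}\log^{1/4+\eps}(1/r)$ does not.

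The second application says how singular the noise can be if Xiong's hypothesis on $G$ is kept.

\begin{thm}\label{half}
The modulus $\rho(r)=\sqrt r$ satisfies \eqref{test} if and only if $\int_0^1dt/\kappa(t)=\infty$. If $q(t)\asymp\log^m(e/t)$ on $(0,1]$ with $m\ge0$, this holds if and only if $m\le1$. In particular, it holds for logarithmically correlated noise.
\end{thm}

Section \ref{sec2} constructs weak solutions. Section \ref{sec3} treats the obstacle problem, and Section \ref{sec4} uses it to prove Theorem \ref{main}(a). Section \ref{sec5} estimates the support of nonnegative solutions. Theorems \ref{nonu} and \ref{main}(b) are proved in Section \ref{sec6}, and the applications in Section \ref{sec7}. Constants $C$ may change from line to line, and $\|\cdot\|_{L^p}$ denotes the norm of a random variable.

Three limits of our results should be noted. First, \eqref{noise} is stronger than Dalang's condition $\kappa(1)<\infty$, and we claim nothing without it. Second, as in \cite{X}, the constant in \eqref{mod} is uniform, whereas \cite{MP,RS,LXY} let the H\"older constant grow with $x$ and $u$. Third, the solutions in Theorem \ref{nonu} take both signs. Uniqueness among nonnegative solutions is a different problem; see \cite{BMP,Chen} and the recent counterexample of Li and Sun \cite{LS} for the density of super-Brownian motion.

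\section{Existence of solution to SPDE}\label{sec2}

Since $\Ga$ is positive definite, $q$ is nonincreasing and $p_t*\Ga\le q(t)$. In particular, the $\Ga$-measures of unit balls are bounded, and so is $\Ga*J$. By \eqref{noise}, $q(t)\le Ct^{-\vt}$ on bounded intervals.

We expand the noise in independent Brownian motions. Take an orthonormal basis $\{k_i\}$ of $L^2(U,\lambda)$ and a complete orthonormal system $\{f_l\}\subset C_0^\infty$ for $\|\cdot\|_\Ga$. For a function $g(a,x)$ and $j=(i,l)$, put
\[
g^j(x)=(\Ga*f_l)(x)\int_Ug(a,x)k_i(a)\lambda(da).
\]
The factor $\Ga*f_l$ is bounded, and $(1_Og)^j=1_Og^j$ for $O\subset\RR^d$. There are independent Brownian motions $B^j$ with $\int fg\,dW=\sum_j\int\ip{g_s^j}f\,dB^j_s$. From $2|g(y)||g(y')|\le|g(y)|^2+|g(y')|^2$ we get
\[
\sum_j\ip{g^j}f^2\le\big\||f||g|\big\|_\Ga^2\le\|\Ga*|f|\|_\infty\ip{|g|^2}{|f|} .
\]
Writing $\|g\|_0$ for the $\cX_0$-norm of $|g|$, we have in particular
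\begin{equation}\label{HS}
\sum_j\ip{g^j}f^2\le C\|f/J\|_\infty^2\|g\|_0^2,\qquad \sum_j(T_tg^j)^2\le q(t)\,T_t|g|^2 .
\end{equation}
Also $|\De J|\le dJ$, and $T_t$ is a strongly continuous semigroup on $\cX_0$.

For predictable fields $b$ and $g$, consider the linear equation
\begin{equation}\label{lin}
\partial_tv=\tfrac12\De v+b+\int_Ug\,\dot W .
\end{equation}
By \eqref{HS} and a cutoff, its weak form extends to smooth time-dependent test functions that are $O(J)$ together with their derivatives. As usual, it is therefore equivalent to the mild form $v_t=T_tv_0+Z_t$, where
\[
Z_t=\int_0^tT_{t-s}b_s\,ds+\sum_j\int_0^tT_{t-s}g^j_s\,dB^j_s .
\]
From now on let $\nu=(1-\vt)/3$. We record some standard estimates.

\begin{lemma}\label{conv}
Let $p>2/(1-\vt)$, $t,t'\le T$ and $N_s(y)=\big\||b_s(y)|+|g_s(y)|\big\|_{L^p}$.

\textup{(a)} $\EE\sup_{s\le t}\|Z_s\|_0^p\le C\,\EE\int_0^t(\|b_s\|_0^p+\|g_s\|_0^p)\,ds$, and $Z$ is continuous in $\cX_0$ if the right side is finite.

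\textup{(b)} $\|Z_t(x)\|_{L^p}^2\le C\int_0^t(t-s)^{-\vt}\,T_{t-s}(N_s^2)(x)\,ds$.

\textup{(c)} If $N_s(y)\le Ae^{\ell|y|}$ with $\ell\in\{0,1\}$, then for $|x-x'|\le1$,
\[
\|Z_t(x)-Z_{t'}(x')\|_{L^p}\le CAe^{\ell|x|}\big(|t-t'|^{1/2}+|x-x'|\big)^{2\nu}.
\]
The constants depend on the noise only through the bound $q(t)\le Ct^{-\vt}$.
\end{lemma}

\begin{proof}
By \eqref{HS}, $\sum_j\|T_tg^j\|_0^2\le Ct^{-\vt}\|g\|_0^2$. Part (a) follows by the factorization method \cite[Section 7.1]{DZ}, with an exponent in $(1/p,(1-\vt)/2)$. Burkholder's and Minkowski's inequalities give
\begin{equation}\label{BDG}
\Big\|\int\phi\,dW\Big\|_{L^p}^2\le C\int\big\|\,\|\phi_s(\cdot)\|_{L^p}\big\|_\Ga^2\,ds .
\end{equation}
Together with the bound leading to \eqref{HS}, this proves (b).

For (c), let $s\le s'\le T$ and $\delta=|s-s'|^{1/2}+|x-x'|$. We have
\[
|p_s(x-y)-p_{s'}(x'-y)|\,e^{\ell|y|}\le Ce^{\ell|x|}(\delta/\sqrt s)^{2\nu}\big(p_{4s}(x-y)+p_{4s'}(x'-y)\big).
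\]
This follows from the mean value theorem if $\delta\le\sqrt s/2$, and is immediate otherwise. Insert it in \eqref{BDG}, and use $\|p_s\|_\Ga^2=q(2s)$ and $2\nu+\vt<1$. The stochastic integral between $t$ and $t'$ contributes at most $CAe^{\ell|x|}|t-t'|^{(1-\vt)/2}$. The same kernel bounds handle the drift.
\end{proof}

Suppose that $N$ is bounded on $[0,T]\times\RR^d$ for all $p$ and $T$. Apply Kolmogorov's criterion on each unit cube and sum over the cubes. This shows that $Z$ is jointly continuous and that
\begin{equation}\label{sup}
\sup_{t\le T,\,x\in\RR^d}\frac{|Z_t(x)|}{1+|x|}\quad\text{has moments of all orders.}
\end{equation}
It also shows that a family of such $Z$, with uniform bounds on $N$, is tight in $C(\RR_+\times\RR^d)$ and in $C(\RR_+,\cX_0)$.

\begin{prop}\label{exist}
Assume \eqref{mod} and \eqref{growth}, with any modulus. Then \eqref{spde} has a weak solution for each $F\in\cX_0$, and every solution satisfies $\EE\sup_{t\le T}\|u_t\|_0^p<\infty$. If $F=0$, there is a jointly continuous solution satisfying \eqref{sup} and
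\begin{equation}\label{ptw}
\sup_{t\le T,\,x\in\RR^d}\EE|u_t(x)|^p\le C,
\end{equation}
where $C$ depends on the coefficients only through their linear growth constant.
\end{prop}

\begin{proof}
For the moment bound, stop when $\|u_t\|_0$ reaches a large level, and apply Lemma \ref{conv}(a), Gronwall's inequality and Fatou's lemma.

Let $G_n$ be a mollification of $G$ in $u$ at scale $1/n$. It is Lipschitz in $u$, and $|G_n-G|\le K\rho(1/n)$. By Lemma \ref{conv}(a), the Picard iterates $u^{n,k}$ started from $T_tF$ converge to a solution $u^n$ with coefficient $G_n$. Let $m_k(t)$ be the essential supremum in $x$ of $\|u^{n,k}_t(x)-u^{1,k}_t(x)\|_{L^p}^2$. Since $|G_n(u)-G_1(u')|\le C(1+|u-u'|)$, Lemma \ref{conv}(b) gives
\[
m_0=0,\qquad m_{k+1}(t)\le C\int_0^t(t-s)^{-\vt}(1+m_k(s))\,ds .
\]
So $m_k$ is bounded uniformly in $k$ and $n$. Hence $u^n-u^1$ has the form $Z$ with uniformly bounded $N$, and $\{u^n\}$ is tight in $C(\RR_+,\cX_0)$. If $F=0$, the same argument applies to $u^n$ itself. It gives tightness in $C(\RR_+\times\RR^d)$ and the bounds \eqref{sup} and \eqref{ptw}, uniformly in $n$.

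Let $(u,(B^j))$ be a limit in law of a subsequence of $(u^n,(B^j))$. Put $g_s=G(s,\cdot,\cdot,u_s)$ and
\[
M_t=\ip{u_t-F}f-\int_0^t\big(\tfrac12\ip{u_s}{\De f}+\ip{H(s,\cdot,u_s)}f\big)ds .
\]
The map $u\mapsto G(s,\cdot,\cdot,u)$ is uniformly continuous for $\|\cdot\|_0$. By \eqref{HS} and the moment bounds, the martingale identities pass to the limit. Thus, in the filtration of $(u,(B^j))$, the $B^j$ are independent Brownian motions and $M$ is a martingale with
\[
d\langle M\rangle_s=\sum_j\ip{g_s^j}f^2ds,\qquad d\langle M,B^j\rangle_s=\ip{g_s^j}f\,ds .
\]
Therefore $M-\sum_j\int\ip{g^j_s}f\,dB_s^j$ has zero bracket, and $u$ is a weak solution.
\end{proof}

\section{Double obstacle problem}\label{sec3}

This section builds the functional that replaces the test functions of Yamada and Watanabe. Fix $h>0$ and $0<\tau\le1$. Define the Hilbert norms
\[
\|\varphi\|_{1,\tau}^2=\|\varphi\|_0^2+\tau\|\nabla\varphi\|_0^2,\qquad \|e\|_*=\sup\{\ip e\varphi_0:\|\varphi\|_{1,\tau}\le1\}\le\|e\|_0 .
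\]
For $v\in\cX_0$, let
\begin{equation}\label{Phi}
\Phi(v)=\sup\Big\{\ip v\psi_0-\frac h2\|\psi\|_{1,\tau}^2:\ \psi\in\cX_1,\ 0\le\psi\le1\Big\}.
\end{equation}
Then $\Phi$ is Lipschitz on $\cX_0$, and $0\le\Phi(v)\le\ip{v^+}J$. Approximating $1_{\{v>0\}}$ by smooth functions shows that $\Phi(v)\to\ip{v^+}J$ as $h\to0$, uniformly in $\tau\le1$.

The supremum has a unique maximizer $\psi=\psi(v)$. It is a projection onto a closed convex subset of $\cX_1$, so it depends continuously on $v$. Put $\mathbf m=\nabla\log J$ and $L=\De+\mathbf m\cdot\nabla$. Then $|\mathbf m|\le1$, and $\ip{L\psi}\varphi_0=-\ip{\nabla\psi}{\nabla\varphi}_0$ in the weak sense. Define
\[
\mu=v-h(\psi-\tau L\psi),\qquad \cR(v,e)=\Phi(v+e)-\Phi(v)-\ip e\psi_0 .
\]

\begin{lemma}\label{obst}
We have $\mu\in\cX_0$, $\|\mu\|_0\le\|v\|_0$ and $h\|\psi\|_{1,\tau}\le\|v\|_0$. Let $O=\{\mu=0\}$. Then
\begin{gather}
\ip{|v|}\psi_0\le2\ip{v^+}J,\label{o1}\\
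\ip v{\De(J\psi)}\le-\frac1{2h\tau}\|1_O(v-h\psi)\|_0^2+C\big(h+\ip{v^+}J\big),\label{o2}
\end{gather}
where $C$ depends only on $d$. For $e,e'\in\cX_0$,
\begin{gather}
0\le\cR(v,e)\le\frac{\|e\|_*^2}{2h},\qquad |\cR(v,e)-\cR(v,e')|\le\frac2h(\|e\|_*+\|e'\|_*)\|e-e'\|_*,\label{o3}\\
\limsup_{\delta\downarrow0}\delta^{-2}\cR(v,\delta e)\le\frac1{2h}\|1_Oe\|_*^2 .\label{o4}
\end{gather}
\end{lemma}

\begin{proof}
The regularity of $\psi$ is classical (cf.\ \cite{BS}); we include the penalization argument. Let $\pi$ be the projection of $\RR$ onto $[0,1]$. Let $\psi_n$ minimize
\[
\frac h2\|\psi\|_{1,\tau}^2-\ip v\psi_0+\frac n2\|\psi-\pi(\psi)\|_0^2
\]
over $\cX_1$, and put $\mu_n=n(\psi_n-\pi(\psi_n))$. Then $h(\psi_n-\tau L\psi_n)+\mu_n=v$. Since $\psi_n\mu_n\ge0$ and $\nabla\psi_n\cdot\nabla\mu_n\ge0$, testing with $\mu_n$ and with $\psi_n$ gives $\|\mu_n\|_0\le\|v\|_0$ and $h\|\psi_n\|_{1,\tau}\le\|v\|_0$.

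Along a subsequence, $\mu_n\to\mu$ weakly in $\cX_0$, and $\psi_n\to\psi$ weakly in $\cX_1$ and strongly in $L^2_{\rm loc}$. The limits satisfy the same bounds, $0\le\psi\le1$, and $h(\psi-\tau L\psi)+\mu=v$. The inequalities $\mu_n(1-\psi_n)\le0\le\mu_n\psi_n$ pass to the limit. Hence
\begin{equation}\label{contact}
\psi=1\ \text{ a.e. on }\{\mu>0\},\qquad\psi=0\ \text{ a.e. on }\{\mu<0\}.
\end{equation}

If $0\le\psi+\varphi\le1$, then $\mu\varphi=-|\mu||\varphi|$ by \eqref{contact}. Expanding \eqref{Phi} around $\psi$ therefore shows that $\psi$ is the maximizer, and that
\[
\cR(v,e)=\sup_{0\le\psi+\varphi\le1}\Big\{\ip e\varphi_0-\ip{|\mu|}{|\varphi|}_0-\frac h2\|\varphi\|_{1,\tau}^2\Big\}.
\]
Only those $\varphi$ with $\|\varphi\|_{1,\tau}\le2\|e\|_*/h$ matter, and \eqref{o3} follows. Off $O$ we have $\delta|e|\le|\mu|+\delta|e|1_{\{0<|\mu|<\delta|e|\}}$. Hence
\[
\cR(v,\delta e)\le\frac{\delta^2}{2h}\big(\|1_Oe\|_*+\|e1_{\{0<|\mu|<\delta|e|\}}\|_0\big)^2,
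\]
which gives \eqref{o4}. Since $\Phi(v)\ge0$, we have $\ip{v^-}\psi_0\le\ip{v^+}\psi_0$, which gives \eqref{o1}.

Finally, $L\psi\in\cX_0$ implies $\psi\in H^2_{\rm loc}$. The first and second derivatives of such a function vanish almost everywhere on each of its level sets. By \eqref{contact}, $\nabla\psi$ and $L\psi$ thus vanish a.e.\ off $O$. So $h\tau L\psi=-w$, where $w=1_O(v-h\psi)$, and
\begin{align*}
\ip v{L\psi}_0&=\ip{w+h\psi}{L\psi}_0=-\frac{\|w\|_0^2}{h\tau}-h\|\nabla\psi\|_0^2,\\
\ip v{\mathbf m\cdot\nabla\psi}_0&\le(\|w\|_0+h\|\psi\|_0)\|\nabla\psi\|_0\le\frac{\|w\|_0^2}{2h}+\frac h2\|\psi\|_0^2+h\|\nabla\psi\|_0^2 .
\end{align*}
Now $\De(J\psi)=J(L\psi+\mathbf m\cdot\nabla\psi)+\psi\De J$. Adding the two lines and using $\tau\le1$ and \eqref{o1}, we obtain \eqref{o2}.
\end{proof}

The map $v\mapsto\mu$ is weakly continuous, hence Borel. Although $\Phi$ is not twice differentiable, it satisfies an It\^o inequality.

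\begin{lemma}\label{ito}
Let $v$ be a continuous $\cX_0$-valued solution of \eqref{lin}. Suppose that, for all $T$,
\[
\EE\sup_{s\le T}\|v_s\|_0^2+\EE\int_0^T(\|b_s\|_0^2+\|g_s\|_0^2)\,ds<\infty .
\]
Let $\psi_s$ and $O_s$ correspond to $v_s$. Then
\[
\EE\Phi(v_t)\le\EE\Phi(v_0)+\EE\int_0^t\Big(\frac12\ip{v_s}{\De(J\psi_s)}+\ip{b_s}{\psi_s}_0+\frac{2\kappa(\tau)}{h\tau}\|1_{O_s}g_s\|_0^2\Big)ds .
\]
\end{lemma}

\begin{proof}
We first bound the noise in the norm $\|\cdot\|_*$. For $\tilde\varphi=J^{1/2}\varphi$ we have $\int(\tilde\varphi^2+\tau|\nabla\tilde\varphi|^2)dx\le2\|\varphi\|_{1,\tau}^2$. By duality, with $\tilde e=J^{1/2}e$,
\[
\|e\|_*^2\le2\ip{\tilde e}{(1-\tau\De)^{-1}\tilde e}=2\int_0^\infty \exp(-s)\int(T_{\tau s}\tilde e)^2\,dx\,ds .
\]
Since $q$ is nonincreasing, \eqref{HS} yields
\begin{equation}\label{trace}
\sum_j\|g^j\|_*^2\le2\|g\|_0^2\int_0^\infty\exp(-s)q(\tau s)\,ds\le\frac{4\kappa(\tau)}\tau\|g\|_0^2 .
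\end{equation}

In the rest of the proof, constants may depend on $h$ and $\tau$. Put
\[
D_{s,\eps}=v_{s+\eps}-v_s=(T_\eps v_s-v_s)+\int_s^{s+\eps}T_{s+\eps-r}b_r\,dr+\sum_j\int_s^{s+\eps}T_{s+\eps-r}g^j_r\,dB^j_r .
\]
By the definition of $\cR$,
\begin{equation}\label{incr}
\frac1\eps\int_0^t\EE[\Phi(v_{s+\eps})-\Phi(v_s)]\,ds=\frac1\eps\int_0^t\EE\ip{D_{s,\eps}}{\psi_s}_0\,ds+\frac1\eps\int_0^t\EE\cR(v_s,D_{s,\eps})\,ds .
\end{equation}
As $\eps\to0$, the left side tends to $\EE\Phi(v_t)-\EE\Phi(v_0)$. In the first term on the right, the stochastic integral has mean zero, and
\[
\ip{T_\eps v_s-v_s}{\psi_s}_0=\frac12\int_0^\eps\ip{T_rv_s}{\De(J\psi_s)}\,dr,\qquad\|J^{-1}\De(J\psi_s)\|_0\le C\|v_s\|_0 .
\]
So this term converges to $\EE\int_0^t(\frac12\ip{v_s}{\De(J\psi_s)}+\ip{b_s}{\psi_s}_0)\,ds$.

It remains to treat the remainder. Integration by parts and $\|\nabla T_rv\|_0\le Cr^{-1/2}\|v\|_0$ give $\|T_\eps v-v\|_*\le C\sqrt\eps\|v\|_0$. By density of $C_0^\infty$, this norm is $o(\sqrt\eps)$ for each $v$. The operators $T_r$, $r\le1$, are uniformly bounded for $\|\cdot\|_*$, because their adjoints $\varphi\mapsto J^{-1}T_r(J\varphi)$ are uniformly bounded on $\cX_1$. Let
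\[
e^m_{s,\eps}=\sum_{j\le m}g_s^j(B^j_{s+\eps}-B^j_s),
\]
for some enumeration of the indices $j$. By It\^o's isometry, strong continuity of $T_r$ and continuity of time translations in $L^2$,
\[
\limsup_{\eps\to0}\frac1\eps\int_0^t\EE\|D_{s,\eps}-e^m_{s,\eps}\|_*^2\,ds\le\delta_m:=\EE\int_0^t\sum_{j>m}\|g_s^j\|_*^2\,ds .
\]
By \eqref{trace}, $\delta_m\to0$. By \eqref{o3}, replacing $D_{s,\eps}$ with $e^m_{s,\eps}$ changes the upper limit of the last term of \eqref{incr} by $O(\sqrt{\delta_m})$.

Given $\cF_s$, the variable $e^m_{s,\eps}$ has the law of $\sqrt\eps\sum_{j\le m}g^j_s\xi_j$, with independent standard normal $\xi_j$. We apply \eqref{o4} and the reverse Fatou lemma, with the dominating function from \eqref{o3}. This gives
\[
\limsup_{\eps\to0}\frac1\eps\int_0^t\EE\cR(v_s,e^m_{s,\eps})\,ds\le\frac1{2h}\EE\int_0^t\sum_j\|1_{O_s}g^j_s\|_*^2\,ds .
\]
Use \eqref{trace} for $1_{O_s}g_s$, and let $m\to\infty$.
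\end{proof}

\section{Uniqueness for SPDE}\label{sec4}

Write $\kappa^{-1}(y)=\sup\{t\le1:\kappa(t)\le y\}$, so that $\tau_\rho(r)=\kappa^{-1}(r^2/\rho(r)^2)$. Note that $\tau_\rho$ is positive and nondecreasing. The function $\kappa$ is concave, and \eqref{noise} gives $\kappa(\theta t)\le K_0\theta^{1-\vt}\kappa(t)$ for $\theta,t\le1$. Consequently,
\begin{equation}\label{kinv}
\kappa^{-1}(xy)\le Cx^{1/(1-\vt)}\kappa^{-1}(y)\quad(x\ge1),\qquad
\kappa^{-1}(xy)\le\Big(1\vee\frac y{\kappa(1)}\Big)x\,\kappa^{-1}(y)\quad(x\le1).
\end{equation}
The first bound shows that \eqref{test} is unchanged when $\rho$ is multiplied by a constant. Extend $\rho$ by $\rho(r)=r\rho(1)$ for $r>1$. Then \eqref{mod} holds for all $u_1,u_2$, with $2K$ in place of $K$.

\begin{prop}\label{comp}
Assume \eqref{test}. Let $v$ be as in Lemma \ref{ito}, with $b\le K|v|$ and $|g|\le K\rho(|v|)$. Then $\EE\ip{v_t^+}J\le e^{Ct}\,\EE\ip{v_0^+}J$.
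\end{prop}

\begin{proof}
Replacing $\rho$ by $6K\rho$, we may assume $|g|\le\rho(|v|)/6$. Choose $1=r_0>r_1>\cdots$ with $\rho(r_n)=2^{-n}\rho(1)$, and put $\tau_n=\tau_\rho(r_n)$. Then $r_n\to0$. For $r_{n+1}\le r\le r_n$ we have $\rho(r)\ge\rho(r_n)/2$, so \eqref{kinv} gives $\tau_\rho(r)\le C\tau_nr^2/r_n^2$. Thus \eqref{test} implies
\begin{equation}\label{div}
\sum_n\tau_n/r_n=\infty .
\end{equation}

Let $\Phi_n$ be the functional \eqref{Phi} with $h=r_n/2$ and $\tau=\tau_n$. Put $y(t)=\EE\ip{v_t^+}J$. By Lemma \ref{ito}, \eqref{o1} and \eqref{o2},
\[
\EE\Phi_n(v_t)\le y(0)+C\int_0^t(r_n+y(s))\,ds+\frac1{h\tau_n}\EE\int_0^t\!\!\int_{O_s}\Big(2\kappa(\tau_n)|g_s|^2-\frac14(v_s-h\psi_s)^2\Big)J\,dx\,ds,
\]
with $C$ independent of $n$. By the definition of $\tau_n$,
\[
2\kappa(\tau_n)|g|^2\le\frac{r_n^2\rho(|v|)^2}{18\rho(r_n)^2}.
\]
Where $|v|>r_n$, this is at most $v^2/18$, while $\frac14(v-h\psi)^2\ge v^2/16$. So only the set $\{|v|\le r_n\}$ can contribute positively, and
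\begin{equation}\label{key}
\EE\Phi_n(v_t)\le y(0)+C\int_0^t(r_n+y(s))\,ds+\frac{r_n}{\tau_n}\,a_n,
\end{equation}
where
\[
a_n=\EE\int_0^t\!\int1_{\{|v_s|\le r_n\}}\frac{\rho(|v_s|)^2}{\rho(r_n)^2}\,J\,dx\,ds .
\]
Since $\rho(r_n)$ decreases geometrically, $\sum_n1_{\{z\le r_n\}}\rho(z)^2/\rho(r_n)^2\le4/3$ for all $z\ge0$. Hence $\sum_na_n<\infty$. By \eqref{div}, $a_nr_n/\tau_n\to0$ along a subsequence. Passing to the limit in \eqref{key} gives $y(t)\le y(0)+C\int_0^ty(s)\,ds$, and Gronwall's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
By the moment bound in Proposition \ref{exist}, we may apply Proposition \ref{comp} to $v=u^1-u^2$. This gives \eqref{L1}, and hence pathwise uniqueness. Weak existence is in Proposition \ref{exist}. We conclude by the general Yamada--Watanabe theorem \cite{Kur,Ond}: for an evolution equation driven by a sequence of Brownian motions, weak existence and pathwise uniqueness imply strong existence and uniqueness in law.
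\end{proof}

\section{Support of nonnegative solutions}\label{sec5}

In this section and the next, $U$ is a single point. Let $\si$ be regular with indices $\beta,\gamma$, and let $b\ge0$ be a bounded deterministic function of time. We consider jointly continuous solutions $V\ge0$ of
\begin{equation}\label{V}
\partial_tV=\tfrac12\De V+b(t)+\si(V)\dot W
\end{equation}
that have property \eqref{sup}. Without drift, compact support results for such equations are known \cite{MuP,HKY}. We need a quantitative bound that is linear in $b$.

We begin at unit scale. In the next two lemmas $V_0$ may be random, and we assume
\begin{equation}\label{unit}
\si(1)=1,\qquad q(1)\ge1/K_1,\qquad q(t)\le K_1t^{-\vt}\quad(t\le1).
\end{equation}
Constants depend only on $d,\vt,K_1,\beta,\gamma$ and the indicated parameters. Write $P_0$ and $\EE_0$ for conditioning on $\cF_0$, and put
\[
Y_t=\ip{V_t}J,\qquad\iota=\int_0^3b(s)\,ds,\qquad M=Y_0+\iota .
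\]
Let $[f]_R$ be the $\nu$-H\"older seminorm of $f$ on $\{|x|\le R\}$.

\begin{lemma}\label{holder}
For $R\ge1$ and $\frac12\le t\le1$, we have $P_0([V_t]_R>1)\le C_RM$ on $\{M\le2\}$.
\end{lemma}

\begin{proof}
If $M=0$, then $V_t=0$, so assume $M>0$. Fix $p>\max(1/\beta,d/\nu)$, and take all $L^p$ norms under $P_0$. Put
\[
\Lambda_t=M^{1/p}(1+T_tV_0/M),\qquad N_t(x)=\Lambda_t(x)+\|V_t(x)\|_{L^p}.
\]
Since $\EE_0V_t\le M+T_tV_0$, we have $\EE_0V_t\le2\Lambda_t$ and $(\EE_0V_t)^{1/p}\le\Lambda_t$. As $\si(z)\le z^{1/p}+z$, it follows that $\|\si(V_t(x))\|_{L^p}\le N_t(x)$. By \eqref{BDG},
\[
N_t(x)^2\le C\Lambda_t(x)^2+C\int_0^t\|p_{t-s}(x-\cdot)N_s\|_\Ga^2\,ds .
\]

We use the Brownian bridge identity, as is customary for rough initial data (cf.\ \cite{CH}). As a function of $y$, the product $p_{t-s}(x-y)p_s(y-z)$ is $p_t(x-z)$ times a translate of $p_{s(t-s)/t}$. Since $\Lambda_s=T_s\Lambda_0$, this gives
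\[
\big\|\Ga*\big(p_{t-s}(x-\cdot)\Lambda_s\big)\big\|_\infty\le q\big(s(t-s)/t\big)\Lambda_t(x).
\]
Let $\Psi=N^2/\Lambda$. Then $2N(y)N(y')\le\Psi(y)\Lambda(y')+\Psi(y')\Lambda(y)$, and so
\[
\Psi_t\le C\Lambda_t+C\int_0^t\big(s^{-\vt}+(t-s)^{-\vt}\big)T_{t-s}\Psi_s\,ds,\qquad t\le1 .
\]
Fix $t_1\le1$ and $x$. The function $\phi(t)=T_{t_1-t}\Psi_t(x)$ is bounded on $[0,t_1]$ by \eqref{sup}, and
\[
\phi(t)\le C\Lambda_{t_1}(x)+C\int_0^t\big(s^{-\vt}+(t-s)^{-\vt}\big)\phi(s)\,ds .
\]
For large $k$, the integral operator here has norm at most $\frac12$ with respect to $\sup_te^{-kt}|\phi(t)|$. Hence $\phi(t_1)\le C\Lambda_{t_1}(x)$, that is, $N\le C\Lambda$.

In particular, $N_s(y)\le CM^{1/p}e^{|y|}$ for $\frac14\le s\le1$. Restart the mild equation at time $\frac14$. The drift term does not depend on $x$. For $t\ge\frac12$, the gradient of $T_{t-1/4}V_{1/4}$ at $x$ has $L^p$ norm at most $CM^{1/p}e^{|x|}$. With Lemma \ref{conv}(c), we obtain
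\[
\|V_t(x)-V_t(x')\|_{L^p}\le C_RM^{1/p}|x-x'|^{2\nu},\qquad|x|,|x'|\le R .
\]
Kolmogorov's estimate now gives $\EE_0[V_t]_R^p\le C_RM$.
\end{proof}

The next lemma shows that very little of the expected mass comes from the event that the mass stays small.

\begin{lemma}\label{step}
For each $\theta\in(0,1)$ there are $c\in(0,1)$ and $C_\theta$ such that the event $E=\{\sup_{t\le1}Y_t\le c\}$ satisfies
\[
P_0(E^c)\le C_\theta(Y_0+\iota),\qquad
\EE_0\Big[1_E\int V_{t'}(x)e^{-2|x|}dx\Big]\le\theta Y_0+C_\theta\,\iota\quad(1\le t'\le3).
\]
\end{lemma}

\begin{proof}
The process $Y$ is a nonnegative semimartingale. Its drift is bounded in absolute value by $C(Y_t+b(t))$, and $d\langle Y\rangle_t=\|J\si(V_t)\|_\Ga^2\,dt$. So $e^{-Ct}Y_t+C\int_t^3b$ is a nonnegative supermartingale. This gives $\EE_0Y_t\le CM$ and $P_0(E^c)\le CM/c$.

The second claim is trivial if $Y_0>c$. If $Y_0\le c$ and $\iota>1$, it follows from $\EE_0Y_{t'}\le CM$. We may therefore assume $M\le2$. Fix $R\ge1$ and put
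\[
X_t=\int_{|x|\le R}V_t\,dx,\qquad\eps=\frac{(1-\gamma)\nu}{\nu+d}.
\]
Apply the It\^o--Tanaka formula to the concave function $\int_0^y(1-z^\eps)^+dz$. This gives
\begin{equation}\label{occ}
\EE_0\int_0^11_{\{0<Y_t<1\}}Y_t^{\eps-1}\|J\si(V_t)\|_\Ga^2\,dt\le CM .
\end{equation}

We bound the bracket from below. For $|x|\le2R$ we have $p_2(x-z)\ge p_1(z)/C_R$, and hence $p_2*\Ga(x)\ge q(1)/C_R$. Let $f\ge0$ and $f_R=f1_{\{|x|\le R\}}$. Since $\Ga$ is nonnegative and positive definite,
\[
\|f\|_\Ga^2\ge\|f_R\|_\Ga^2\ge\|T_1f_R\|_\Ga^2\ge C_R^{-1}\Big(\int f_R\,dx\Big)^2 .
\]
Consider the event $\Omega_t=\{0<Y_t\le c,\ [V_t]_R\le1\}$. On it, averaging at scale $\ell\le1$ gives $V_t(x)\le\ell^\nu+C_R\ell^{-d}Y_t$ for $|x|\le R$. Taking $\ell=Y_t^{1/(\nu+d)}$, we get $V_t(x)\le C_RY_t^{\nu/(\nu+d)}$. This is at most $1$ if $c$ is small in terms of $R$. Then $\si(V_t)\ge V_t^\gamma\ge C_R^{-1}Y_t^{-\eps}V_t$ on the ball, and \eqref{occ} yields
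\[
\EE_0\int_0^11_{\Omega_t}X_t^2Y_t^{-1-\eps}\,dt\le C_RM .
\]
Also $\EE_0\int_0^11_{\Omega_t}Y_t^{1+\eps}dt\le Cc^\eps M$. By the Cauchy--Schwarz inequality, $\EE_0\int_0^11_{\Omega_t}X_t\,dt\le C_Rc^{\eps/2}M$. On the rest of $\{Y_t\le c\}$ we use $X_t\le C_RY_t\le C_Rc$ and Lemma \ref{holder}. Altogether,
\[
\int_{1/2}^1\EE_0[X_t;\,Y_t\le c]\,dt\le C_Rc^{\eps/2}M .
\]

For $\frac12\le t\le1$ we have $E\subset\{Y_t\le c\}$. By the mild equation,
\[
\EE\Big[\int V_{t'}e^{-2|x|}dx\,\Big|\,\cF_t\Big]\le C\int V_te^{-2|x|}dx+C\iota\le C(X_t+e^{-R}Y_t+\iota).
\]
Averaging over $t$ bounds the expectation in the lemma by $(C_Rc^{\eps/2}+Ce^{-R})M+C\iota$. Choose $R$ large, and then $c$ small.
\end{proof}

We now drop the normalization \eqref{unit} and iterate over scales. For $0<r\le1$, let $h_\si(r)$ be the unique $h>0$ with
\[
h/\si(h)=\sqrt{\kappa(r)} .
\]
The function $h_\si$ is increasing. Since $\kappa(r)\le4\kappa(r/4)$, we have $h_\si(r)\le2^{1/(1-\gamma)}h_\si(r/4)$. Moreover, $h_\si(s)\le z$ if and only if $s\le\tau_\si(z)$. By Fubini's theorem,
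\begin{equation}\label{fub}
\int_0^1\frac{ds}{h_\si(s)}=\int_0^\infty\frac{\tau_\si(z)}{z^2}\,dz .
\end{equation}

A \emph{cube of generation $k\ge0$} is a set $Q=[t_Q,t_Q+r)\times(x_Q+[0,\sqrt r)^d)$ with $r=4^{-k}$, $t_Q\in r\ZZ$ and $x_Q\in\sqrt r\,\ZZ^d$. It splits into $2^{d+2}$ children of generation $k+1$. Set $b=0$ at negative times, and put
\[
\iota_Q=\frac1{h_\si(r)}\int_{t_Q-2r}^{t_Q+r}b(s)\,ds .
\]

\begin{prop}\label{hit}
Let $V_0=0$ and $k_0\ge0$. Let $S$ be a bounded subset of $[0,4^{-k_0})\times\RR^d$, and let $\mathcal T$ be the family of cubes of generation at least $k_0$ that meet $S$. Then
\[
P(V\not\equiv0\text{ on }S)\le C\sum_{Q\in\mathcal T}\iota_Q,
\]
where $C$ depends only on $d,\vt,K_0,\beta,\gamma$.
\end{prop}

\begin{proof}
Extend $V$ to negative times by zero, and $W$ by an independent copy. For a cube $Q$, let $h=h_\si(r)$ and
\[
V^Q_t(x)=h^{-1}V_{t_Q-2r+rt}(x_Q+\sqrt r\,x),\qquad0\le t\le3 .
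\]
This field solves \eqref{V} with coefficient $z\mapsto\si(hz)/\si(h)$, with total drift $\iota_Q$, and with a noise whose function $q$ is $t\mapsto rq(rt)/\kappa(r)$. By \eqref{noise},
\[
rq(r)\le\kappa(r)\le K_0rq(r)/(1-\vt).
\]
Hence \eqref{unit} holds for every $Q$, with $K_1=K_0/(1-\vt)$. Let $Y^Q$ and $E_Q$ be the process and the event of Lemma \ref{step} for $V^Q$. The value of $\theta$ is chosen below.

Let $E^*_Q$ be the intersection of the events $E_{Q'}$ over the strict ancestors $Q'\in\mathcal T$ of $Q$. It belongs to $\cF_{t_Q-2r}$. Put $m_Q=\EE[Y_0^Q;E_Q^*]$. In generation $k_0$ we have $t_Q=0$, so $m_Q=0$. If $Q'$ is a child of $Q$, time $0$ for $V^{Q'}$ corresponds to a time $t'\in[\frac32,\frac94]$ for $V^Q$, and
\[
Y_0^{Q'}\le C_1\int V^Q_{t'}(x)e^{-2|x|}dx,
\]
with $C_1\ge1$ depending only on $d$ and $\gamma$. Take $\theta=2^{-d-3}/C_1$. Lemma \ref{step} gives
\[
m_{Q'}\le2^{-d-3}m_Q+C\iota_Q,\qquad P(E^*_Q\setminus E_Q)\le C(m_Q+\iota_Q).
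\]
Summing the first inequality one generation at a time gives $\sum_{\mathcal T}m_Q\le C\sum_{\mathcal T}\iota_Q$. If some $E_Q$ fails, there is a first failure in its line of ancestors. So the probability that some $E_Q$ with $Q\in\mathcal T$ fails is at most $C\sum_{\mathcal T}\iota_Q$.

Suppose that all these events hold, and let $z\in S$. For every cube $Q\in\mathcal T$ containing $z$,
\[
\int V_{t_Q-2r}(x_Q+\sqrt r\,x)J(x)\,dx\le h_\si(r).
\]
As $r\to0$, we have $h_\si(r)\to0$. Continuity and Fatou's lemma then give $V(z)=0$.
\end{proof}

\section{Nonuniqueness for SPDE}\label{sec6}

Mueller, Mytnik and Perkins \cite{MMP} obtained a nonzero solution from positive and negative immigration that cancels in the limit. We keep that idea; vanishing signed drifts are also used in \cite{LS}. In place of a decomposition into clusters, we use Proposition \ref{hit} and the following inequality. It is an instance of the association principle for monotone Gaussian functionals (cf.\ \cite{Pitt}).

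\begin{lemma}\label{fkg}
Let $\si$ be regular and dominated on $[0,1]$ by a modulus satisfying \eqref{test}. Let $b\ge0$ be bounded and deterministic, and let $w$ solve
\[
\partial_tw=\tfrac12\De w-b(t)+\si(|w|)\dot W,\qquad w_0=0 .
\]
Let $S$ be a bounded space--time set and $A=\{w=0\text{ on }S\}$. If $\phi\ge0$ is predictable, vanishes outside a fixed compact set, and satisfies $\EE\int\|\phi_s\|_\Ga^2\,ds<\infty$, then
\[
\EE\Big[1_A\int\phi\,dW\Big]\ge0 .
\]
\end{lemma}

\begin{proof}
By truncation, we may assume that $\phi$ is bounded. For $\eps>0$, let $P^\eps$ have as density the stochastic exponential of $\eps\int\phi\,dW$. This density has all moments. By Girsanov's theorem, $\dot W^\eps=\dot W-\eps\,\Ga*\phi$ is a noise with covariance $\Ga$ under $P^\eps$. Relative to $W^\eps$, the equation for $w$ has the additional drift $\eps\si(|w|)\,\Ga*\phi\ge0$, and $\Ga*\phi$ is bounded.

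Let $w^\eps$ be the strong solution of the original equation driven by $W^\eps$. Proposition \ref{comp} gives $w^\eps\le w\le0$. By uniqueness in law,
\[
P^\eps(A)\ge P^\eps(w^\eps=0\text{ on }S)=P(A).
\]
Differentiate at $\eps=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonu}]
Increasing $\gamma$, we may assume $\gamma\ge(1+\vt)/2$. Since $\kappa(t)\le Ct^{1-\vt}$, the modulus $r^\gamma$ then has $\tau(r)\ge r/C$, so it satisfies \eqref{test}. Write $h=h_\si$. By \eqref{fub},
\[
\omega(t):=\int_0^{8t}\frac{ds}{h(s)}\longrightarrow0\qquad\text{as }t\downarrow0 .
\]
Constants below may depend on $\|\chi\|_\infty$.

\emph{Step 1: approximating equations.} Let $\eta=2^{-m}$ with $m\ge3$, and put $z_\eta=h(\eta/12)$. Define
\[
\si_\eta(z)=\si(z)\quad(z\ge z_\eta),\qquad\si_\eta(z)=\si(z_\eta)(z/z_\eta)^\gamma\quad(z\le z_\eta).
\]
Then $\si_\eta$ is regular with the same indices, $\si_\eta\le\si$, and $\si_\eta\to\si$ uniformly as $\eta\to0$. Also $h_{\si_\eta}(r)=h(r)$ for $r\ge\eta/12$. Since $\si_\eta$ is $\gamma$-H\"older, Theorem \ref{main}(a), Proposition \ref{comp} and Lemma \ref{fkg} apply to it.

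Put $I_i=((i-\frac12)\eta,i\eta]$ and $b^i_s(x)=2\chi(x)1_{I_i}(s)$. Let $u^i$ solve
\[
\partial_tu^i=\tfrac12\De u^i+\sum_{j=1}^i(-1)^jb^j+\si_\eta(|u^i|)\dot W,\qquad u^i_0=0,
\]
with the same noise for all $i\ge0$. In particular, $u^0=0$. Let $u^{(\eta)}$ be the solution with all the pulses; it equals $u^n$ on $[0,n\eta]$. By Proposition \ref{exist}, these fields are continuous and satisfy \eqref{sup} and \eqref{ptw}. By Proposition \ref{comp} and the mild equation,
\[
D^i:=(-1)^i(u^i-u^{i-1})\ge0,\qquad\EE D^i_t(x)=2\int_{I_i}T_{t-s}\chi(x)\,ds\quad(t\ge i\eta).
\]
We claim that, for $i\eta\le t\le\frac18$ and all $x$,
\begin{equation}\label{gain}
\EE|u^i_t(x)|-\EE|u^{i-1}_t(x)|\ge\EE D^i_t(x)-C\eta\,\omega(t),
\end{equation}
with $C$ independent of $\eta$ and $i$.

We treat even $i$; for odd $i$, apply the same argument to $-u^i$, $-u^{i-1}$ and $-W$. Put $D=D^i$, $s_0=(i-1)\eta$ and $s_1=s_0+\eta/2$. Let $w$ be as in Lemma \ref{fkg}, with coefficient $\si_\eta$ and $b=2\|\chi\|_\infty1_{[0,s_0]}$. By Proposition \ref{comp}, $w\le0$ and $w\le u^{i-1}$. Wherever $w=0$, we thus have $u^i\ge u^{i-1}\ge0$. This has two consequences. First,
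\[
|u^i|-|u^{i-1}|\ge D-2D1_{\{w<0\}} .
\]
Second, the noise coefficient $g=\si_\eta(|u^i|)-\si_\eta(|u^{i-1}|)$ of $D$ is nonnegative on $\{w=0\}$. By the first consequence, \eqref{gain} follows from
\begin{equation}\label{loss}
\EE[D_t(x);\,w_t(x)=0]\ge\EE D_t(x)-C\eta\,\omega(t),
\end{equation}
which we prove in the next two steps.

\emph{Step 2: a Brownian path rarely meets the support of $w$.} Let $\xi_s=x+B_{t-s}$, where $B$ is an independent $d$-dimensional Brownian motion. Fix $0<\delta\le\eta/4$. For $s_1\le s\le t$, let $S_s$ be the open $\delta$-neighborhood in $\RR^{1+d}$ of the graph of $\xi$ over $[s,t]$. Put $A_s=\{w=0\text{ on }S_s\}$. We show that
\begin{equation}\label{avoid}
P(A_{s_1}^c)\le C\omega(t).
\end{equation}

The field $V=-w$ solves \eqref{V} with coefficient $\si_\eta$ and noise $-W$. Condition on $\xi$, and apply Proposition \ref{hit} to $S_{s_1}$, with $2t\le4^{-k_0}<8t$. Suppose that a cube $Q$ of time length $r$ meets $S_{s_1}$ and has $\iota_Q>0$. Then
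\[
t_Q-2r<s_0\qquad\text{and}\qquad t_Q+r>s_0+\eta/4 .
\]
So $r>\eta/12$, which gives $\iota_Q\le Cr/h(r)$ and $\delta<3r$. For a given $r$ there are at most three values of $t_Q$. Moreover, $Q$ is within $\delta$ of the graph of $\xi$ over $[s_1,t\wedge(s_1+6r)]$. The number of such cubes is therefore at most
\[
C\Big(1+r^{-1/2}\sup_{s_1\le s\le t\wedge(s_1+6r)}|\xi_s-\xi_{s_1}|\Big)^d,
\]
which has bounded expectation. Hence $P(A_{s_1}^c)\le C\sum_{k\ge k_0}4^{-k}/h(4^{-k})\le C\omega(t)$.

\emph{Step 3: mass is not lost along such paths.} Let $\zeta\ge0$ be a smooth probability density with compact support in the open $\delta$-ball of $\RR^{1+d}$. Put $\bar D=\zeta*D$ and $\bar b=\zeta*b^i$. At points $z$ with time coordinate in $[s_1,t]$, the weak form gives
\[
(\partial_s-\tfrac12\De)\bar D=\bar b+\Xi,\qquad\Xi(z)=\int\zeta(z-\cdot)\,g\,dW .
\]
The first identity provides a smooth version of $\Xi$. By \eqref{ptw}, $\sup_z\EE\,\Xi(z)^2<\infty$. By \eqref{sup}, $\bar D$ and its derivatives grow at most linearly in space.

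Fix the noise. Apply It\^o's formula to $r\mapsto\bar D(t-r,x+B_r)$, stopped at $r=t-s_1$ or when the distance from $(t-r,x+B_r)$ to $\{w<0\}$ first drops below $\delta$. Discard the terminal value, which is nonnegative. The event $A_t$ depends only on the noise, and off $A_t$ the path is stopped at once. With $\EE^B$ denoting expectation over $B$, we get
\begin{equation}\label{FK}
1_{A_t}\bar D(t,x)\ge\EE^B\int_{s_1}^t1_{A_s}(\bar b+\Xi)(s,\xi_s)\,ds .
\end{equation}

Now fix $\xi$ and $s$ instead, and let $z=(s,\xi_s)$. On $A_s$ we have $g\ge0$ on the support of $\zeta(z-\cdot)$. So on $A_s$ the integral $\int\zeta(z-\cdot)g^-dW$ has zero bracket, and it vanishes. By Lemma \ref{fkg},
\[
\EE[1_{A_s}\Xi(z)\mid\xi]=\EE\Big[1_{A_s}\int\zeta(z-\cdot)\,g^+\,dW\,\Big|\,\xi\Big]\ge0 .
\]
Take expectations in \eqref{FK}, and use Fubini's theorem, $A_{s_1}\subset A_s$ and \eqref{avoid}. This gives
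\[
\EE[\bar D(t,x);\,w_t(x)=0]\ge\int_{I_i}\EE\,\bar b(s,\xi_s)\,ds-C\eta\,\omega(t).
\]
As $\delta\to0$, $\bar D(t,x)\to D_t(x)$ in $L^1$, and the integral tends to $\EE D_t(x)$. This proves \eqref{loss}, and hence \eqref{gain}.

\emph{Step 4: passage to the limit.} Let $t$ be a dyadic rational, and take $\eta$ so small that $n=t/\eta$ is an integer. By the triangle inequality,
\[
\EE|u_t^{(\eta)}(x)|\le\sum_{i\le n}\EE D^i_t(x).
\]
If $t\le\frac18$, summing \eqref{gain} shows that the two sides differ by at most $Ct\,\omega(t)$. As $\eta\to0$, the right side tends to $\int_0^tT_s\chi(x)\,ds$.

The bound \eqref{ptw} is uniform in $\eta$. So $\{u^{(\eta)}\}$ is tight in $C(\RR_+\times\RR^d)$ and in $C(\RR_+,\cX_0)$. The alternating drift contributes $O(\eta)$ to the weak form, and $\si_\eta\to\si$ uniformly. As in the proof of Proposition \ref{exist}, any limit point $u$ is a weak solution of \eqref{scalar}. By uniform integrability and continuity in $t$, we have $\EE|u_t(x)|\le\int_0^tT_s\chi(x)\,ds$ for all $t$, and
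\[
\EE|u_t(x)|\ge\int_0^tT_s\chi(x)\,ds-Ct\,\omega(t),\qquad t\le\tfrac18 .
\]
Divide by $t$ and let $t\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
We construct a regular $\si$ with $\si\le\rho$ on $[0,1]$ and $\int_0^1\tau_\si(r)r^{-2}dr<\infty$. Take $\beta=\frac14$, $\gamma=\frac{3+\vt}4$ and
\[
\si(r)=\inf_{0<s\le1}\rho(s)\max\{(r/s)^\beta,(r/s)^\gamma\}.
\]
The two monotonicity properties are clear, and so is $\si\le\rho$ on $[0,1]$.

Since $\tau_\rho$ is nondecreasing and \eqref{test} fails, $\sum_{j\ge0}2^j\tau_\rho(2^{-j})<\infty$. In particular, $\tau_\rho(s)\le Cs$. For small $s$ this gives
\[
s^2/\rho(s)^2=\kappa(\tau_\rho(s))\le Cs^{1-\vt}.
\]
Hence $\rho(s)\ge s^\gamma/C$ on $(0,1]$, and $\si(1)>0$. So $\si$ is regular. Next,
\[
\frac{r^2}{\si(r)^2}=\sup_{0<s\le1}\frac{s^2}{\rho(s)^2}\min\{(r/s)^{3/2},(r/s)^{(1-\vt)/2}\}.
\]
By \eqref{kinv} and the continuity of $\kappa^{-1}$,
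\[
\frac{\tau_\si(r)}r\le C\sup_{0<s\le1}\frac{\tau_\rho(s)}s\Big(\frac rs\wedge\frac sr\Big)^{1/2}
\le C\sum_{j\ge0}2^j\tau_\rho(2^{-j})\Big(2^jr\wedge\frac1{2^jr}\Big)^{1/2}.
\]
The right side is integrable against $dr/r$, as required.

The coefficient $G(u)=\si(|u|)$ satisfies \eqref{mod} and \eqref{growth}. Theorem \ref{nonu} with $\chi=1$ gives a nonzero solution, and zero is a solution driven by the same noise.
\end{proof}

\section{White and colored noises}\label{sec7}

It remains to evaluate the test in the two applications.

\begin{proof}[Proof of Theorem \ref{riesz}]
By scaling, $q(t)=q(1)t^{-\alpha/2}$. So \eqref{noise} holds with $\vt=\alpha/2$, and
\[
\tau_\rho(r)\asymp(r/\rho(r))^{4/(2-\alpha)},\qquad0<r\le1 .
\]
This gives the stated integral. For $\si(r)=r^\gamma\log^m(A+1/r)$ we have $|r\si'(r)/\si(r)-\gamma|\le|m|/\log A$, so $\si$ is regular when $A$ is large. Near zero,
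\[
\frac{\tau_\si(r)}{r^2}\asymp r^{-1-4(\gamma-\gamma_c)/(2-\alpha)}\log^{-4m/(2-\alpha)}(1/r).
\]
Its integral diverges exactly in the cases listed. Apply Theorem \ref{main}(a) in those cases, and Theorem \ref{nonu} in the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
For $\si(r)=\sqrt r$ we have $h_\si=\kappa$, so the first claim follows from \eqref{fub}. If $q(t)\asymp\log^m(e/t)$, then \eqref{noise} holds for every $\vt\in(0,1)$, and $\kappa(t)\asymp t\log^m(e/t)$. The integral $\int_0^1dt/\kappa(t)$ then diverges if and only if $m\le1$. A covariance function comparable to $\log(1/|x|)$ near the origin has $m=1$.
\end{proof}

\end{document}
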